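\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Rs}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Ps}{\mathcal P}
\newcommand{\vp}{\varphi}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Riemann problem for the focusing nonlinear Schr\"odinger equation:
Long-time asymptotics by continuation in the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Riemann problem for the focusing nonlinear Schr\"odinger equation asks for the long-time behavior of a solution that initially equals one plane wave on the left and another on the right. Along a ray $x/t=\xi$, nonlinear steepest descent requires a phase function $h(z;\xi)$. This is an Abelian integral on a hyperelliptic surface $\Rs_\xi$ whose imaginary part has a prescribed distribution of signs. The genus changes with $\xi$, and for colliding waves the existence of $h$ has been known only in some ranges of the parameters.

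We prove that the phase function exists and is unique for every pair of plane waves and every ray. Its genus is at most three and changes finitely many times. Outside finitely many rays we obtain the leading term of the solution, with an error that decays as a power of $t$. Neither eigenvalues nor spectral singularities are excluded. On the whole $\xi$-line, $|q|^2$ converges weakly to a continuous self-similar profile. The existence proof follows the continuation principle of Tovbis and Venakides and rests on a convex minimization problem in at most four real variables.
\end{abstract}

\section{Introduction}

The Riemann problem for the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iq_t+\tfrac12q_{xx}+|q|^2q=0
\end{equation}
is the Cauchy problem with initial data satisfying
\begin{equation}\label{data}
q_0(x)=A_\pm e^{-2iB_\pm x+i\delta_\pm}\qquad\text{for }\pm x>L.
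\end{equation}
We assume that $L\ge0$, that $q_0$ is piecewise $C^1$, and that $E_\pm=B_\pm+iA_\pm$ are distinct points of the upper half-plane $\C_+$. The solution is the one given by the inverse scattering transform (Section \ref{rhp}). This is the basic model of a dispersive shock in a modulationally unstable medium. The Whitham equations are elliptic here, so there are no real characteristics from which to read off the wave pattern.

The problem was studied through Whitham theory by Bikbaev \cite{Bik}. Rigorous results use the nonlinear steepest descent method \cite{DZ} for a matrix Riemann--Hilbert problem (RHP), together with a $g$-function \cite{DVZ}. Buckingham and Venakides \cite{BV} treated a symmetric collision. The limiting cases $A_-=0$ and $E_+=E_-$ were treated in \cite{BKS} and in \cite{BM,BLM}, respectively. Boutet de Monvel, Lenells and Shepelsky \cite{BLS1} considered general data \eqref{data}. For colliding waves of equal amplitude they described several scenarios, with sectors of genus up to three, supported by numerical and local arguments. In \cite{BLS2} they carried out the analysis inside a sector of genus three. Scattering theory for steps between elliptic waves has been developed recently in \cite{GJZZ}. To our knowledge, it has remained open whether a $g$-function exists for all $E_\pm$ and all $\xi=x/t$, and whether the number of sectors is finite. We settle both questions and derive the asymptotics.

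Let us describe the object to be constructed. Put $\theta(z)=z^2+\xi z$. Consider a real rational function
\[
\vp(z)=\theta'(z)^2+O(1/z),\qquad z\to\infty,
\]
whose finite poles are simple and nonreal. We call $\vp$ a \emph{phase} if there is a continuous function $u$ on $\C$ with the following two properties.
\begin{itemize}
\item Away from the zeros and poles of $\vp$, locally $u=|\Im h|$ for a primitive $h$ of $\sqrt\vp$. Near infinity this holds with $h=\theta+O(1/z)$.
\item The function $u$ vanishes at all zeros and finite poles of $\vp$.
\end{itemize}
By Lemma \ref{geom} below, $\{u>0\}\cap\C_+$ consists of two domains $D_+$ and $D_-$. An arc $\Gamma\subset\{u=0\}$ joins $\R$ to infinity and divides $\C_+$ into a right part $\Omega_+\supset D_+$ and a left part $\Omega_-\supset D_-$. The right Jost solution branches at $E_+$ and has to be recessive in $D_+$. The left one branches at $E_-$ and has to be recessive in $D_-$. This leads to the \emph{sign conditions}
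\begin{equation}\label{signs}
E_\pm\notin D_\pm,\qquad \vp\text{ has no pole in }\Omega_\pm\setminus\{E_\pm\}.
\end{equation}
A phase satisfying \eqref{signs} is called \emph{admissible}. A \emph{break} is a value of the parameters at which the graph $\{u=0\}$ changes its type.

Tovbis and Venakides \cite{TV}, working on the semiclassical limit, observed that sign conditions need not be proved again after each break. At a generic break the phases of the two adjacent genera coincide, and so do their parameter derivatives. The failure of an inequality for one phase therefore forces the required inequality for the other. Degenerate breaks have codimension two and can be bypassed. Related continuation arguments appear in \cite{Ber}.

We use this scheme in the space of parameters $(E_+,E_-,\xi)$. The theorem of \cite{TV} does not apply directly. It requires the branchpoints to stay away from $\R$ and the contour to avoid the singularities of the scattering data, and both requirements fail here. We replace its determinantal formula by a variational formula, and its local sign computation by a maximum principle. The outcome, stated precisely in Theorems \ref{exist}, \ref{finite} and \ref{main}, is as follows.

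\medskip
{\it\noindent\underline{Solution of the Riemann problem.} For all $E_\pm$ and every real $\xi$ there is exactly one admissible phase $\vp_\xi$. The Riemann surface $\Rs_\xi$ of $\sqrt{\vp_\xi}$ has genus at most three. Finitely many rays divide the half-plane $t>0$ into sectors, in each of which $q$ is asymptotic to a modulated finite-gap solution with spectral curve $\Rs_\xi$. An explicit breather term must be added only if the scattering Wronskian vanishes at one of finitely many points determined by $E_\pm$.}
\medskip

The variational formula is proved in Section \ref{var} and the continuation theorem in Section \ref{cont}. Section \ref{rays} treats the breaking rays. The RHP and its model are described in Section \ref{rhp}, and the asymptotics is proved in Section \ref{asy}. We do not give uniform asymptotics in the transition zones between sectors.

\section{Variational formula}\label{var}

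\begin{lemma}\label{geom}
For every phase, $u=0$ on $\R$. The set $\{u>0\}\cap\C_+$ has exactly two components $D_+$ and $D_-$, which contain the far parts of the rays $\arg z=\pi/4$ and $\arg z=3\pi/4$. Both are simply connected. The set $G=\{u=0\}$ is a finite graph, in which a pole of $\vp$ has valence $1$ and a zero of order $j$ has valence $j+2$. Its part in $\C_+$ consists of trees, each attached to $\R$ at one point. Exactly one tree is unbounded, and it contains a unique arc $\Gamma$ from $\R$ to infinity.
\end{lemma}

\begin{proof}
The function $u$ has no critical points in $\{u>0\}$. Along the flow of $\nabla u/|\nabla u|^2$ the value of $u$ grows at unit rate and $\Re h$ is constant. The flow therefore exists for all positive times, and it retracts $\{u>0\}$ onto $\{u\ge C\}$. Since $h=\theta+O(1/z)$, for large $C$ the latter set consists of four half-planes in the coordinate $h$. Thus $\{u>0\}$ has four components, all simply connected. Complex conjugation preserves none of them, so $u=0$ on $\R$.

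The valences follow from the local form of $h$. The graph has no cycles in $\C$ because it has no bounded faces. The set $G\cup\{\infty\}$ is connected because the faces are simply connected. Finally, the unbounded tree reaches $\R$ because $D_+\ne D_-$.
\end{proof}

Let $S\subset\C_+$ be finite. Consider the functions
\[
\vp=\theta'^2+\psi,\qquad \psi(z)=\sum_{E\in S\cup\bar S}\frac{a_E}{z-E},\qquad a_{\bar E}=\overline{a_E}.
\]
Put $V_0=(\bar\theta-\theta)/\theta'$ and $\varkappa_0=\db V_0=\overline{\theta'}/\theta'$, and define
\begin{equation}\label{func}
\A(\psi)=\int_\C\bigl(|\vp|-\Re(\varkappa_0\vp)\bigr)\,dA-\pi\sum_{E\in S\cup\bar S}a_EV_0(E).
\end{equation}
The integrand is nonnegative and is $O(|z|^{-4})$. Minimizing a regularized area to obtain real periods is an idea used by Eynard and Oukassi \cite{EO}. The differentials $\vp\,dz^2$ obtained below are half-plane differentials in the sense of \cite{GW}.

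\begin{theorem}\label{min}
There is exactly one phase $\vp_S$ whose poles lie in $S\cup\bar S$ and whose function $u$ vanishes on $S$. It corresponds to the unique minimizer of $\A$, and it depends continuously on $\xi$ and on the points of $S$.
\end{theorem}

\begin{proof}
The function $\A$ is convex. It is strictly convex, because the identity $|\vp_1+\vp_2|=|\vp_1|+|\vp_2|$ forces $\vp_1/\vp_2$ to be constant, and hence equal to $1$. By Fatou's lemma,
\[
\liminf_{\tau\to+\infty}\frac{\A(\tau\psi)}{\tau}\ge\int\bigl(|\psi|-\Re(\varkappa_0\psi)\bigr)\,dA-\pi\sum a_EV_0(E).
\]
The function $\varkappa_0\psi$ has mean zero on large circles centered at $-\xi/2$. So the right side is $+\infty$ if $\psi\notin L^1$. If $\psi\in L^1$, then $\psi=O(z^{-3})$, and by Stokes' formula the right side equals $\int|\psi|$. Hence $\A$ is coercive and has a unique minimizer. Since $\A$ is convex and jointly continuous in $\psi$ and the parameters, the minimizer is continuous in the parameters.

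Put $\varkappa=\bar\vp/|\vp|$ and
\begin{equation}\label{V}
V(z)=V_0(z)+\frac1\pi\int\frac{\varkappa(\zeta)-\varkappa_0(\zeta)}{z-\zeta}\,dA(\zeta).
\end{equation}
The density is bounded and is $O(|\zeta|^{-3})$. Therefore $V$ is locally H\"older continuous with every exponent less than $1$, and
\[
\db V=\varkappa,\qquad V-V_0=O(1/z),\qquad V(\bar z)=\overline{V(z)}.
\]
The first variation of $\A$ is $-\pi\sum V(E)\,\delta a_E$. So $\psi$ is the minimizer if and only if $V=0$ on $S$.

Suppose $V=0$ on $S$. Let $h$ be a local primitive of $\sqrt\vp$ and put $f=Vh'$. Then $\db f=\overline{h'}$, so $f-\bar h$ is holomorphic. The function $f$ is defined up to sign and tends to zero at the zeros of $\vp$ and at $S\cup\bar S$. At infinity, $\pm f=\bar\theta-\theta+O(1)$. Thus $|\Re f|$ is a bounded subharmonic function on $\C$ that vanishes somewhere, and $\Re f\equiv0$.

The holomorphic function $f-\bar h+h$ is then an imaginary constant. After adjusting the primitive we have $f=-2i\Im h$. For large real $z$ the function $f$ is also real, hence zero, so near infinity we may take $h=\theta+O(1/z)$. Consequently $\vp$ is a phase, with
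\begin{equation}\label{u}
u=\tfrac12|V|\,|\vp|^{1/2},
\end{equation}
and $u=0$ on $S$.

Conversely, let $\vp$ be a phase as in the statement. The function $(\bar h-h)/h'$ is single-valued. It extends continuously by zero to the zeros and poles of $\vp$, and it vanishes on $S$. It solves $\db V=\varkappa$ and differs from $V_0$ by $o(1)$ at infinity. By Liouville's theorem it equals \eqref{V}, so $\vp$ is the minimizer.
\end{proof}

\begin{lemma}\label{stable}
A compact subset of $D_\pm(\vp_S)$, or of $\Omega_\pm(\vp_S)$, remains in that set under small changes of $\xi$ and of the points of $S$.
\end{lemma}

\begin{proof}
By \eqref{V} and \eqref{u}, $u$ depends continuously on the parameters, locally uniformly off $S\cup\bar S$. A compact subset of $D_\pm$ can be joined inside $D_\pm$ to the corresponding sector at infinity. This proves the first assertion.

Around a point of $\Omega_+$ take a small closed disc in $\Omega_+$ whose boundary avoids $S$ and the zeros of $\vp_S$. Near each boundary point, $h$ is a conformal coordinate for all nearby parameters. There the perturbed set $\{u>0\}$ has at most two components, and each contains a fixed point of the unperturbed $D_+$. So the circle misses the perturbed $D_-$. This domain is connected and unbounded, so the whole disc misses it. The open disc therefore lies in the perturbed $\Omega_+$. The case of $\Omega_-$ is the same.
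\end{proof}

\section{Continuation across a break}\label{cont}

Theorem \ref{min} takes care of all breaks at which the set of poles does not change. It remains to show that one of the four phases $\vp_S$, $S\subset\{E_+,E_-\}$, is admissible. The next lemma is an elementary case of the subharmonicity of the distance between two harmonic maps into a tree; see \cite{GS}.

\begin{lemma}\label{comp}
Let $S_+,S_-\subset\C_+$ be finite. For a given $\xi$ there is at most one phase such that, for both signs, $S_\pm\cap D_\pm=\emptyset$ and all poles in $\Omega_\pm$ belong to $S_\pm$.
\end{lemma}

\begin{proof}
Given such a phase, attach a label to each point of $D_\pm$. The label consists of the sign $\pm$ and of the germs of $\sqrt{z-E}$, $E\in S_\pm$, continued inside $D_\pm$ from their principal values at infinity.

The labels on the two sides of an edge of $G\cap\C_+$ are different. For an edge of $\Gamma$, the signs differ. Any other edge, say in $\Omega_+$, is crossed once by a Jordan curve that otherwise lies in $D_+$. This curve encloses a leaf of $G$, which is a point of $S_+$, and the corresponding root changes sign.

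Let $u$ and $\tilde u$ belong to two such phases. Put $\Delta=|u-\tilde u|$ where the labels agree, and $\Delta=u+\tilde u$ elsewhere. This function is continuous, vanishes on $\R$, and is $O(1/z)$ at infinity.

Off a finite set we can write locally $u=|y|$ with $y$ harmonic, with one label on $\{y>0\}$ and a different one on $\{y<0\}$. If one of these sets is empty, give it a label used nowhere else. Write $\tilde u=|\tilde y|$ in the same way. The two pairs have zero, one or two labels in common. After changing the signs of $y$ and $\tilde y$ if necessary, $\Delta$ equals respectively
\[
|y|+|\tilde y|,\qquad \max\bigl(|y-\tilde y|,\,-y-\tilde y\bigr),\qquad |y-\tilde y|.
\]
So $\Delta$ is subharmonic in $\C_+$, and $\Delta\equiv0$ by the maximum principle.
\end{proof}

We call a set $S\subset\{E_+,E_-\}$ \emph{correct at $E_\pm$} if
\[
E_\pm\notin D_\pm(\vp_S)\ \text{ in case }E_\pm\notin S,\qquad
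E_\pm\notin\Omega_\mp(\vp_S)\ \text{ in case }E_\pm\in S.
\]
If $S$ is correct at both points, then $\vp_S$ is admissible. The next statement says that when a sign condition fails for one phase, it holds for the adjacent one.

\begin{corollary}\label{switch}
If $S\subset\{E_-\}$, then at least one of $S$ and $S\cup\{E_+\}$ is correct at $E_+$. The same is true with the signs interchanged.
\end{corollary}

\begin{proof}
Otherwise $E_+\in D_+(\vp_S)$ and $E_+\in\Omega_-(\vp_{S\cup\{E_+\}})$. Both phases then satisfy the conditions of Lemma \ref{comp} with $S_+=S$ and $S_-=S\cup\{E_+\}$, so they coincide. But $u(E_+)>0$ for the first and $u(E_+)=0$ for the second.
\end{proof}

\begin{theorem}\label{exist}
For all distinct $E_+,E_-\in\C_+$ and all $\xi\in\R$ there is exactly one admissible phase $\vp_\xi$. It depends continuously on $(E_+,E_-,\xi)$.
\end{theorem}

\begin{proof}
Uniqueness is Lemma \ref{comp} with $S_\pm=\{E_\pm\}$. Let $\mathcal U$ be the set of parameters for which some $S$ is correct at both points. By Lemma \ref{stable}, each $S$ contributes a closed set, so $\mathcal U$ is closed. It is not empty: if $B_+<-\xi/2<B_-$, then $S=\emptyset$ is correct, with $\vp=\theta'^2$.

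Take a point of $\mathcal U$ with admissible phase $\vp$. Let $S$ consist of those $E_\pm$ that lie in the corresponding $\Omega_\pm$. By \eqref{signs}, $S$ contains the poles in $\C_+$ and lies in $G$, so $\vp=\vp_S$. There are three cases.

a) Neither point lies on $\Gamma$. By Lemma \ref{stable}, $S$ remains correct at both points for nearby parameters.

b) Exactly one point, say $E_+$, lies on $\Gamma$. Then $u(E_+)=0$, so the two adjacent phases coincide:
\[
\vp_S=\vp_{S\cup\{E_+\}}.
\]
By Lemma \ref{stable}, both sets remain correct at $E_-$ for nearby parameters. By Corollary \ref{switch}, one of them is correct at $E_+$.

c) Both points lie on $\Gamma$. Then $\vp=\theta'^2$ and $B_+=B_-=-\xi/2$.

Thus $\mathcal U$ is open outside the set $\{B_+=B_-=-\xi/2\}$. This set and the excluded set $\{E_+=E_-\}$ have codimension two in $\C_+^2\times\R$, so their complement is connected and dense. Hence $\mathcal U$ is the whole parameter space. Continuity follows because $\vp_\xi$ coincides with a continuous function $\vp_S$ on each of four closed sets that cover this space.
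\end{proof}

For the admissible phase, $\Omega_\pm\setminus D_\pm$ is either empty or a single arc from $E_\pm$ to $\R\cup\Gamma$. We call it a \emph{main arc}. The branchpoints of $\sqrt{\vp_\xi}$ in $\C_+$ are the poles and the points where exactly one main arc meets $\Gamma$. Their number $n$ is at most four. So $\Rs_\xi$ has genus $n-1\le3$ if $n\ge1$, and it is a pair of spheres if $n=0$.

\section{Breaking rays and continuity of $h_\xi$}\label{rays}

From now on $E_\pm$ are fixed. A function on $\Rs_\xi$ is called odd if it changes sign when the sheets are interchanged. Let $dp$ be the odd differential of the second kind with real periods whose only poles are over infinity, where
\[
p=z+p_1(\xi)/z+O(z^{-2})
\]
on the first sheet. By uniqueness and Schwarz symmetry, $\Im p$ defines an odd harmonic function that vanishes over $\R$. We shall see that $\Im p=\partial_\xi\Im h$. The next two lemmas are our counterparts of the statements on $h_x$ and $h_t$ in \cite{TV}.

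\begin{lemma}\label{pcont}
The coefficient $p_1(\xi)$ is continuous on $\R$, including the breaks.
\end{lemma}

\begin{proof}
The function $|\Im p|$ is subharmonic, so $|\Im p|\le|\Im z|$ by the maximum principle. Let $\xi_j\to\xi$. Over a compact set that avoids $E_\pm$, $\bar E_\pm$ and the zeros of $\vp_\xi$, the covers $\Rs_{\xi_j}$ and $\Rs_\xi$ are identified for large $j$. Every limit point of the functions $\Im p(\cdot\,;\xi_j)$ is odd, harmonic, bounded by $|\Im z|$, and equal to $\Im z+o(1)$ at infinity. Its finite singularities are removable, so it equals $\Im p(\cdot\,;\xi)$.
\end{proof}

\begin{lemma}\label{noarc}
The functions $\Im h$ and $\Im p$ do not both vanish on an arc in $\C_+$.
\end{lemma}

\begin{proof}
On such an arc the real rational functions $f_1=dp/dh$ and $f_2=(df_1/dh)^2$ would take real values. By L\"uroth's theorem, $\R(f_1,f_2)=\R(y)$ for some rational function $y$. Hence $\vp\,dz^2=df_1^2/f_2$ is the pull-back under $y$ of a rational quadratic differential. Its only pole of order at least two is $\infty$, so $y$ is totally ramified there. But $f_1\sim1/(2z)$ has a simple zero at infinity, so $\deg y=1$. Then $z\in\R(f_1,f_2)$ is real on the arc, a contradiction.
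\end{proof}

\begin{theorem}\label{finite}
There is a finite set $\Xi_0$, depending only on $E_\pm$, such that on each component of $\R\setminus\Xi_0$:
\begin{enumerate}
\item[(i)] $\vp_\xi$ is real analytic in $\xi$, the multiplicities of its zeros and poles and the topological type of $G$ are constant, and $\partial_\xi\Im h=\Im p$;
\item[(ii)] $\vp_\xi$ has no multiple zero in $\C_+$;
\item[(iii)] neither $E_+$ nor $E_-$ lies on $\Gamma$.
\end{enumerate}
Moreover, the set $\Ps$ of points of $\C_+$ that lie on $\Gamma$ for infinitely many $\xi$ is finite.
\end{theorem}

\begin{proof}
We use two known facts. A convergent integral of a semialgebraic function is, as a function of the parameters, definable in $\R_{\rm an,exp}$ \cite{CLR,CM}. This structure is o-minimal and has analytic cell decomposition \cite{DM}. In particular, a definable subset of $\R$ is a finite union of points and intervals. Also, a definable function of one variable is piecewise analytic, and a definable one-parameter family of sets is piecewise topologically trivial, with finitely many pieces in both cases.

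A) The functions \eqref{func} and \eqref{V} are definable. So, therefore, are the minimizers $\vp_S$, the functions \eqref{u}, the families $D_\pm$, $\Gamma$, $\Omega_\pm$, and the admissible phase. This gives $\Xi_0$ and the first assertions of (i). Since the multiplicities are constant and the poles do not move, $\partial_\xi h'=\partial_\xi\vp/(2h')$ has at most inverse square root singularities. Thus $\partial_\xi\Im h$ is odd, harmonic, locally bounded, and equal to $\Im z+o(1)$ at infinity. It is therefore $\Im p$.

If (ii) or (iii) failed for infinitely many $\xi$, it would fail on an interval on which (i) holds. We show that this is impossible, and then enlarge $\Xi_0$. We need the following identity. If $n=2$ and $R=z^2+\xi_0z+\cdots$ is the square root of the quartic that defines $\Rs_\xi$, then
\begin{equation}\label{hR}
\Im h=\Im R+(\xi-\xi_0)\Im p.
\end{equation}
Indeed, the difference of the two sides is odd, harmonic and bounded.

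B) Suppose (ii) fails on an interval. Then both main arcs meet $\Gamma$ at one point $z_0(\xi)\in\C_+$, and $\Rs_\xi$ is the fixed elliptic curve branched at $E_\pm,\bar E_\pm$. Differentiating $\Im h(z_0(\xi);\xi)=0$ and using $h'(z_0)=0$, we get $\Im p(z_0)=0$. By \eqref{hR}, also $\Im R(z_0)=0$. Lemma \ref{noarc} now shows that $z_0$ is constant.

Then $R'(z_0)=p'(z_0)=0$. With $P=(z-z_0)(z-\bar z_0)$, this gives
\[
p'=P/R,\qquad R^2=P^2+R(z_0)^2,\qquad R(z_0)^2>0.
\]
So $p'$ is real and nonzero inside the vertical segment from $\Re z_0$ to $z_0$. This is impossible, because $\Im p$ vanishes at both ends.

C) Suppose $z_0=E_+$ lies on $\Gamma$ for an interval of $\xi$; the other case is symmetric. The only possible pole in $\C_+$ is $E_-$, which we write as $E=B+iA$. If $n=0$, then $\Gamma$ lies on the moving line $\Re z=-\xi/2$, a contradiction. If $n=1$, then up to real constants $p=\nu$ and $h=(z+B+\xi)\nu$, where $\nu^2=(z-E)(z-\bar E)$. These cannot both be real at $z_0$.

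Let $n=2$, and let $\alpha(\xi)=a+ib$ be the second branchpoint. It is not constant. Otherwise $h'=R'+(\xi-\xi_0)p'$ would be bounded at $\alpha$ for two values of $\xi$, whereas $R'$ is not. So we may assume $\alpha\ne z_0$. From $\Im h(z_0)=\Im p(z_0)=0$ and \eqref{hR} we get
\[
\Im\bigl[(z_0-E)(z_0-\bar E)(z_0^2-2az_0+a^2+b^2)\bigr]=0.
\]
Thus $\alpha$ moves on a fixed vertical line or circle centered on $\R$. Call this curve $\ell$. The cross-ratio $|\alpha-E|^2/|\alpha-\bar E|^2$ is not constant on $\ell$. Hence the elliptic curves form a non-isotrivial algebraic family over the complexification of $\ell$. The monodromy group of such a family has finite index in $SL_2(\mathbb Z)$.

We have $dh=2(z-\mu)(z-\alpha)(z-\bar\alpha)\,dz/R$ with $\mu\in\R$. The absence of a residue at infinity gives
\[
2(\mu-B)(a-B)=A^2-b^2.
\]
Here $a\ne B$, since $\alpha\ne E$. So $dh$ depends rationally on $(a,b)$. Complex conjugation reverses some nonzero homology class. The period of $dh$ over this class is both imaginary and real, so it vanishes. By analytic continuation the periods vanish over the whole monodromy orbit of the class, and therefore $dh$ is exact. Then $dh=dR$, which is false at $\alpha$.

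D) By Lemma \ref{noarc} and definability, for each $\xi\notin\Xi_0$ the functions $\Im h$ and $\Im p$ have finitely many common zeros in $\C_+$. A point of $\Ps$ lies on $\Gamma$ for an interval of $\xi$, so it is such a common zero for some rational $\xi$. Thus $\Ps$ is countable and definable, and hence finite.
\end{proof}

\section{The Riemann--Hilbert problem and its model}\label{rhp}

The spectral problem for \eqref{nls} is
\[
\Psi_x=\begin{pmatrix}-iz&q\\-\bar q&iz\end{pmatrix}\Psi.
\]
Put $\nu_\pm=\sqrt{(z-E_\pm)(z-\bar E_\pm)}$. At $t=0$ the Jost solutions are determined by
\begin{align*}
\psi_+&=e^{i(\nu_++B_+)x}\Bigl(\frac{-iq_0(x)}{z-B_++\nu_+},\ 1\Bigr)^{T},&&x>L,\\
\psi_-&=e^{-i(\nu_-+B_-)x}\Bigl(1,\ \frac{-i\overline{q_0(x)}}{z-B_-+\nu_-}\Bigr)^{T},&&x<-L.
\end{align*}
The \emph{Jost vectors} $v_\pm(z)=\psi_\pm(0,z)$ are holomorphic and nonzero on the finite part of the Riemann surface of $\nu_\pm$. The determinant of the two branches of $v_\pm$ is a nonzero constant times $\nu_\pm$. For real $z$ we have $|v_\pm|^2=2\nu_\pm/(z-B_\pm+\nu_\pm)$.

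The principal branches are those with $\nu_\pm\sim z$. For these, $(v_-,v_+)=I+O(1/z)$ in $\overline{\C_+}$, and $v_\pm=O(e^{C|\Im z|})$ in the lower half-plane. The \emph{Wronskian}
\[
\omega=\det(v_-,v_+)
\]
lives on the four-sheeted surface of $(\nu_+,\nu_-)$, which is connected because $E_+\ne E_-$. So $\omega$ has finitely many zeros over any compact set.

We use the inverse problem in the form introduced by Bilman and Miller \cite{BiM}. Choose $r_0>|E_\pm|$ so that the principal branch of $\omega$ has no zeros for $|z|\ge r_0$, $\Im z\ge0$. In this region put $\Phi_\infty=(v_-/\omega,\,v_+)$. Put $\Phi_\infty=I$ for $|z|<r_0$, and extend by $\Phi_\infty(\bar z)^\dagger=\Phi_\infty(z)^{-1}$. The RHP asks for an entire matrix $T(z;x,t)$ such that
\begin{equation}\label{m}
m=T\,\Phi_\infty\,e^{i(zx+z^2t)\sigma_3}
\end{equation}
is normalized to $I$ at infinity in the $L^2$ sense. At $t=0$ it is solved by the fundamental solution with $T(z;0,0)=I$.

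The jump of $m$ is Schwarz symmetric. On $\R$ it is positive definite and equals $I+O(1/z)$. So the RHP is uniquely solvable for all real $x,t$, by Zhou's vanishing lemma \cite{Zh}. For $t>0$ the oscillatory factors of the jump can be moved off $\R$ near infinity, and the usual dressing argument gives a smooth solution $q$ of \eqref{nls}. It differs from an $L^2$ solution of the free equation by a function that is continuous up to $t=0$, and it attains \eqref{data} in $L^2_{\rm loc}$.

We use only the following standard properties. The matrix $T$ is unitary on $\R$, and $\det T=1$. For fixed $x$ and $t>0$, we have $m=O(1+|\Im z|^{-1/2})$ for large $z$, and nontangentially
\begin{equation}\label{rec}
m=I+\frac{m_1}z+o\Bigl(\frac1z\Bigr),\qquad q=2i(m_1)_{12},\qquad |q|^2=2i\,\partial_x(m_1)_{11}.
\end{equation}

Now let $\xi\notin\Xi_0$. The graph $G$ has exactly $n$ bounded edges in $\C_+$, namely the main arcs and the bounded edges of $\Gamma$. Orient them away from $\R$, and orient $\R$ from left to right. The subscripts $l,r$ denote left and right boundary values. In $D_\pm$ take the branch $h=\theta+O(1/z)$, so that $\Im h=\pm u$. The numbers
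\begin{equation}\label{c}
c_e=h_l-h_r\ \text{ on an edge of }\Gamma,\qquad c_e=-(h_l+h_r)\ \text{ on a main arc}
\end{equation}
are real constants, and $c_e=0$ on the unbounded edge. For $\beta\in\R^n$ put
\[
J_e=e^{i\beta_e\sigma_3}\ \text{ on a bounded edge of }\Gamma,\qquad
J_e=e^{i\beta_e\sigma_3}J_0\ \text{ on a main arc},
\]
where $J_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{model}
There is a unique matrix $M$, holomorphic in $\C_+$ off the bounded edges, with the following properties. It has the jumps $M_l=M_rJ_e$, it is unitary on $\R$, $\det M=1$, and $M(\infty)=I$. It is $O(|z-\alpha|^{-1/4})$ at each branchpoint $\alpha$ and bounded elsewhere. Moreover,
\begin{equation}\label{Mbound}
\|M(z)\|\le\prod_{\alpha\in\C_+}\Bigl|\frac{z-\bar\alpha}{z-\alpha}\Bigr|^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The product of the jumps around a branchpoint has eigenvalues $\pm i$. So there is a local solution equal to $(z-\alpha)^{\sigma_3/4}$ times a piecewise constant matrix. Near all other points there are piecewise constant solutions. Holomorphic vector bundles on a disc are trivial, so these local solutions give an invertible solution $M^0$ of the jump relations near $\overline{\C_+}\cup\{\infty\}$.

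The jumps are unitary, so $M^0M^{0\dagger}$ is smooth and positive on $\R\cup\{\infty\}$. Factor it as $HH^\dagger$ with $H$ holomorphic and invertible in $\C_+$. Up to a constant unitary factor, $M=H^{-1}M^0$. Uniqueness follows by reflection and Liouville's theorem. Finally, $\log\|M\|$ is subharmonic across the edges, and the maximum principle gives \eqref{Mbound}.
\end{proof}

Define the $2\pi$-periodic function
\begin{equation}\label{F}
F_\xi(\beta)=2i\lim_{z\to\infty}zM_{12}(z).
\end{equation}
Let $c^p$ be defined by \eqref{c} with $p$ in place of $h$. By the dressing argument,
\[
(y,\tau)\mapsto F_\xi\bigl(\beta+yc^p+\tau(c-\xi c^p)\bigr)
\]
solves \eqref{nls}. It is a finite-gap solution with spectral curve $\Rs_\xi$; see \cite{BBEIM,TVZ} for its expression through theta functions. It is zero for $n=0$ and a plane wave for $n=1$. By Theorem \ref{finite}(i), $c^p$ and $c-\xi c^p$ are the $x$- and $t$-derivatives of $t\,c(x/t)$.

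\section{Long-time asymptotics}\label{asy}

By \eqref{signs}, the principal branch of $v_\pm$ extends holomorphically to $D_\pm$. For $\xi\notin\Xi_0$ it also continues across $\partial D_\pm$, except at a pole of $\vp_\xi$. On $\Gamma$ we always evaluate $\omega$ on these branches.

Only finitely many points can ever be zeros of $\omega$ on $\Gamma$. Indeed, for large positive $\xi$ take $h=(z+B_++\xi)\nu_+$, up to a real constant. Its critical points are real, and $\Im h>0$ on the semicircle $|z|=r_0$ in $\C_+$. So this phase is admissible, and $\Gamma$ lies in $|z|>r_0$ and carries the principal branches. Large negative $\xi$ is similar. For bounded $\xi$, the branches on $\Gamma$ are principal outside a fixed disc.

Let $\Xi$ consist of $\Xi_0$ and of those $\xi$ at which one of these finitely many points enters or leaves $\Gamma$, or the set of vertices of $\Gamma$. The real endpoint counts as a vertex. By definability, $\Xi$ is finite. Fix a compact interval $K\subset\R\setminus\Xi$. For $\xi\in K$ the graph and its marked points move continuously without collisions, so the constructions and estimates below are uniform.

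We first complete the Jost vectors to matrices of determinant one:
\[
\Phi=(w,v_+)\ \text{ in }D_+,\qquad \Phi=(v_-,w)\ \text{ in }D_-.
\]
Near an edge in $\C_+$, let $w$ be a multiple of the Jost vector continued from the other side of the edge. Near a real edge, let $w$ be a multiple of $J_0\overline{v_\pm(\bar z)}$. Away from the edges, let $w$ be orthogonal to $v_\pm$. The condition $\det\Phi=1$ fixes the multiples. It is affine in $w$, so these choices can be glued by a partition of unity.

We impose the edge prescriptions on thin neighborhoods of the edges. These are sectors of fixed opening at the zeros of $\vp_\xi$ and at infinity. They contain full discs about the poles of $\vp_\xi$ and about the zeros of $\omega$ interior to edges. Near a zero $z_0$ of $\vp_\xi$ we use only the two adjacent edge prescriptions, with weights depending on $\arg(h-h(z_0))$. Near infinity the weights depend on $\arg z$. Direct computation gives
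\[
\begin{array}{lll}
\Phi_l=\Phi_rf^{\sigma_3},&f=\omega,&\text{on }\Gamma,\\
\Phi_l=\Phi_rf^{\sigma_3}J_0,&f=\text{const}\cdot\nu_\pm^{\pm1},&\text{on the main arc in }\Omega_\pm,\\
\Phi^\dagger\Phi=f^{\sigma_3},&f=|v_\pm|^{\mp2},&\text{on }\R\cap\partial D_\pm.
\end{array}
\]

Choose a branch of $\log f$ on each edge, real on $\R$ and vanishing at infinity. At a zero interior to an edge, continue it along a small detour on the left. We seek a function $s$ with $s(\bar z)=-\overline{s(z)}$ and $s(\infty)=0$, and real constants $d_e$, such that
\begin{equation}\label{s}
s_l-s_r=-\log f+id_e\ \text{ on }\Gamma\cup\R,\qquad s_l+s_r=\log f-id_e\ \text{ on the main arcs}.
\end{equation}
Here $d_e=0$ except on the $n$ bounded edges in $\C_+$.

Let $R\sim z^n$ be the radical of $\Rs_\xi$, cut along the main arcs and their conjugates. Let $j$ be the right side of \eqref{s}, extended to $G$ by the symmetry. Then
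\begin{equation}\label{sform}
s(z)=\frac{R(z)}{2\pi i}\int_G\frac{j(\zeta)\,d\zeta}{R_l(\zeta)(\zeta-z)},
\quad\text{provided}\quad
\int_G\frac{\zeta^{i}j(\zeta)}{R_l(\zeta)}\,d\zeta=0,\quad 0\le i<n.
\end{equation}
By symmetry these are $n$ real linear equations for $d=(d_e)$. They have a unique solution $d(\xi)$. Indeed, in the homogeneous case $|\Re s|$ is subharmonic in $\C_+$. It vanishes on the boundary, apart from finitely many points where it grows at most logarithmically. So $\Re s=0$, and then $s=0$ and $d=0$.

At distance $r$ from a vertex or from a zero of $f$ we have $s=O(\log^2r)$. Elsewhere $s$ is bounded. The matrix
\begin{equation}\label{Y}
Y=\Phi\,e^{(s+ith)\sigma_3}
\end{equation}
is unitary on $\R$ and has the jumps $J_e$ with $\beta=tc+d$. From now on $M$ is taken with this $\beta$. Then $X^{\rm out}=MY^{-1}$ has no jumps.

\begin{lemma}\label{local}
The matrix $X^{\rm out}$ is holomorphic at the poles of $\vp_\xi$, and meromorphic at the zeros of $\omega$ interior to edges. In a fixed disc about a zero $\alpha\in\C_+$ of $\vp_\xi$ there is a meromorphic matrix $X^\alpha$ of determinant one such that
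\begin{equation}\label{match}
X^\alpha(X^{\rm out})^{-1}=I+O(1/t)
\end{equation}
on the outer half of the disc. It has a pole at most at $\alpha$, and only if $\omega$ vanishes there on an adjacent edge of $\Gamma$. All pole orders are bounded independently of $t$.
\end{lemma}

\begin{proof}
An odd harmonic function on the branched double cover of a punctured disc has an expansion in half-integer powers. If it is $O(\log^2r)$, it is therefore bounded. At a pole of $\vp_\xi$ this applies to $\Re s-\frac12\log|f|$ and gives $Y=O(r^{-1/4})$. So $X^{\rm out}=O(r^{-1/2})$, and the singularity is removable. At a zero of $\omega$ interior to an edge, $s_l+\log f-id_e$ and $s_r$ form one holomorphic function. So $X^{\rm out}$ is meromorphic there.

Three sectors meet at $\alpha$. Let $v_1,v_2,v_3$ be their Jost vectors, which are holomorphic at $\alpha$ by Theorem \ref{finite}(iii). With indices modulo three, put
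\[
\Delta=\prod_j\det(v_j,v_{j+1}),\qquad \hat v_j=\Delta^{-1/2}\det(v_{j+1},v_{j+2})\,v_j.
\]
Then $\sum\hat v_j=0$ and $\det(\hat v_j,\hat v_{j+1})=1$. In sector $j$ the Jost column of $Y$ has the form $e^{\tau_j\mp ith}\hat v_j$, where $\tau_j$ does not depend on $t$. The jumps of $Y$ show that $\tau_j+\tau_{j+1}$ is an imaginary constant on the common edge. So the functions $\Re\tau_j$ define an odd harmonic function, and they are bounded.

Define a conformal coordinate $\zeta$ by $\zeta^3=-\frac94(h-h(\alpha))^2$. Let $a_j=(y_j,y_j')^T$, where $y_j$ solves Airy's equation and is recessive in sector $j$. Normalize so that $\sum a_j=0$ and $\det(a_j,a_{j+1})=1$. Define the matrix $\mathsf A$ by $\mathsf A\hat v_j=a_j(t^{2/3}\zeta)$, $j=1,2,3$.

The second of the two columns of $Y$ in sector $j$, the one containing $w$, is proportional to $\chi\hat v_{j+1}-(1-\chi)\hat v_{j-1}$, where $\chi$ is the gluing weight. On the outer half of the disc, the asymptotics of the Airy functions therefore gives
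\[
\mathsf AY=t^{-\sigma_3/6}N\,\bigl(I+O(1/t)\bigr),\qquad N=\zeta^{-\sigma_3/4}C_je^{\mp\tau_j\sigma_3}\ \text{ in sector }j.
\]
The constant matrices $C_j$ have determinant one and are bounded in $t$. The matrix $N$ has the same jumps as $Y$, since it is obtained from $t^{\sigma_3/6}\mathsf AY$ by replacing each $a_j$ by its leading term. Put
\[
X^\alpha=MN^{-1}t^{\sigma_3/6}\mathsf A.
\]
The sign of $\Delta^{1/2}$ cancels, so $X^\alpha$ is single-valued and meromorphic. Relation \eqref{match} follows from \eqref{Mbound}. If $\Delta(\alpha)\ne0$, then $\mathsf A$ is holomorphic, and so is $MN^{-1}=O(r^{-1/2})$.
\end{proof}

The possible poles in this lemma stay on $\Gamma$ for an interval of $\xi$, so they belong to $\Ps$. We remove them by a Darboux factor. Let $b_0$ be the scalar Blaschke product that cancels them, with $b_0(\infty)=1$. From the germs of $b_0X^{\rm out}$ and $b_0X^\alpha$ at these points, split off on the left successive factors
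\[
I-\Pi+\frac{z-z_0}{z-\bar z_0}\,\Pi,
\]
with $\Pi$ an orthogonal projection of rank one, until all the germs are invertible. The product $\Theta$ of these factors has determinant $b_0^2$. Put
\begin{equation}\label{B}
\B=b_0\Theta^{-1},\qquad b(x,t)=2i\lim_{z\to\infty}z\,\B_{12}(z).
\end{equation}
The matrix $\B$ removes the poles and is unitary on $\R$. It satisfies $\det\B=1$ and $\|\B^{\pm1}\|\le1/|b_0|$ in $\C_+$. If there are no poles, then $\B=I$ and $b=0$.

At a real zero $\mu$ of $\vp_\xi$, the function $h-h(\mu)$ vanishes to order $k_\mu\in\{2,3,4\}$. Here $k_\mu-1$ is the number of edges in $\C_+$ that end at $\mu$. Put $k=\max k_\mu$. Thus $k=2$ unless two arcs reach $\R$ at the same point.

\begin{theorem}\label{main}
Let $q$ be the solution of \eqref{nls}, \eqref{data}. Uniformly for $\xi=x/t$ in compact intervals disjoint from the finite set $\Xi$,
\begin{equation}\label{asym}
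q(x,t)=F_\xi\bigl(t\,c(\xi)+d(\xi)\bigr)+b(x,t)+O\bigl(t^{-1/k}\log^5t\bigr),\qquad t\to+\infty.
\end{equation}
Here $c$, $F_\xi$, $d$ and $b$ are given by \eqref{c}, \eqref{F}, \eqref{sform} and \eqref{B}. The functions $F_\xi$ and $c$ depend only on $E_\pm$. The term $b$ vanishes identically unless some branch of $\omega$ has a zero in the finite set $\Ps$.
\end{theorem}

\begin{proof}
A) Put $X=\B X^{\rm out}$ outside the discs of Lemma \ref{local}, and $X=\B X^\alpha$ in their inner halves. On the outer halves put
\[
X=\B\exp\bigl(\chi\log\bigl[X^\alpha(X^{\rm out})^{-1}\bigr]\bigr)X^{\rm out},
\]
with a radial cutoff $\chi$. Then $X$ is smooth in $\C_+$ and $\det X=1$. It is unitary on $\R$ away from the real zeros $\mu$. As in the $\db$ method \cite{MM}, we estimate $W=(\db X)X^{-1}$.

The matrix $\Phi^{-1}\db\Phi$ has only one nonzero entry $\eta$, in position $(2,1)$ in $D_+$ and in position $(1,2)$ in $D_-$. Hence
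\[
\|Y^{-1}\db Y\|\le|\eta|\,e^{2|s|-2tu}.
\]
On the support of $\eta$ we have the following bounds.
\begin{itemize}
\item Near infinity, $\eta=O(e^{C|z|})$ and $u\ge|z|^2/C$.
\item At small distance $r$ from a real zero $\mu$, $\eta=O(r^{-C})$ and $u\ge r^{k_\mu}/C$.
\item Elsewhere outside the inner discs, $\eta$ is bounded and $u\ge1/C$.
\end{itemize}
The matrices $\B$ and $M$ are bounded on these sets. Let $H_\mu$ be the upper half-disc with center $\mu$ and radius
\[
\rho_\mu=(t^{-1}\log^3t)^{1/k_\mu}.
\]
Together with \eqref{match}, the bounds give $\|W\|\le Ct^{-1}e^{-|z|}$ outside $\bigcup H_\mu$.

Replace $W$ by zero in the half-discs and extend it by $W(z)=-W(\bar z)^\dagger$. For large $t$, the problem $\db Z=-ZW$, $Z(\infty)=I$, has a unique solution, given by a Neumann series. It satisfies
\[
Z=I+O(1/t),\qquad Z=I+Z_1/z+o(1/z),\qquad Z_1=O(1/t).
\]
Also $\det Z=1$, and by uniqueness $Z$ is unitary on $\R$. Thus
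\[
\E=T(ZX)^{-1}
\]
is holomorphic in $\C_+\setminus\bigcup H_\mu$, has determinant one, and is unitary on the real part of the boundary.

B) Near infinity,
\begin{equation}\label{inf}
\E Z\B M=TY=m\,e^{-it\theta\sigma_3}\,\Phi_\infty^{-1}\Phi\,e^{(s+ith)\sigma_3}.
\end{equation}
The matrix $\Phi_\infty^{-1}\Phi$ is lower triangular in $D_+$ and upper triangular in $D_-$, with bounded diagonal. Its off-diagonal entry is $O(e^{C\Im z})$ and vanishes in a sector about $\Gamma$. In \eqref{inf} this entry is multiplied by a factor of size $e^{-2t|\Im\theta|}$, so it contributes a bounded term.

Extend $\E$ across $\R$ by reflection. It is then holomorphic for large $z$ and is $O(1+|\Im z|^{-1/2})$. By the mean value property it is bounded, so it is holomorphic at infinity. On a ray in $D_+$ close to the vertical direction, \eqref{inf} reads
\begin{equation}\label{ray}
\E Z\B M=m\,e^{(s+it(h-\theta))\sigma_3}.
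\end{equation}
Hence $\E=I+\E_1/z+\cdots$. Comparing the $(1,2)$ entries, we obtain
\begin{equation}\label{err}
q=F_\xi(tc+d)+b+2i(\E_1+Z_1)_{12}.
\end{equation}

C) It remains to estimate $\E_1$. Unitarity allows us to do this without a parametrix at the real zeros. The function $g=\log\|\E\|$, with the operator norm, is nonnegative and subharmonic outside the half-discs. It vanishes on the real boundary and at infinity. Let $g_*$ be its maximum on the semicircles $|z-\mu|=\rho_\mu$. The harmonic measure of these semicircles gives
\begin{equation}\label{hm}
g(z)\le Cg_*\sum_\mu\frac{\rho_\mu\Im z}{|z-\mu|^2}
\qquad\text{if }|z-\mu|\ge2\rho_\mu\text{ for all }\mu.
\end{equation}
So there is a constant $\Lambda$ such that $g\le g_*/2$ on the semicircles $|z-\mu|=\Lambda\rho_\mu$ for large $t$. By \eqref{Y},
\[
\log\|(ZX)^{\pm1}\|\le C\log^3t\qquad\text{for }\rho_\mu\le|z-\mu|\le\Lambda\rho_\mu.
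\]
Hence $\log\|T\|\le g_*/2+C\log^3t$ on the larger semicircles. The matrix $T$ is holomorphic inside them and unitary on their diameters, so the same bound holds inside. Returning to $\E$ on the smaller semicircles, we find
\[
g_*\le\tfrac12g_*+2C\log^3t.
\]
Thus $g_*=O(\log^3t)$.

The matrix $\E_1$ is traceless and anti-Hermitian, so $yg(iy)\to\|\E_1\|$ as $y\to\infty$. By \eqref{hm},
\[
\|\E_1\|\le C\log^3t\,\max_\mu\rho_\mu=O\bigl(t^{-1/k}\log^5t\bigr).
\]
Now \eqref{asym} follows from \eqref{err}.
\end{proof}

\begin{corollary}
For all real $\xi_1<\xi_2$,
\[
\lim_{t\to\infty}\frac1t\int_{\xi_1t}^{\xi_2t}|q(x,t)|^2\,dx=\int_{\xi_1}^{\xi_2}2p_1(\xi)\,d\xi.
\]
The limiting density $2p_1$ is continuous on $\R$ and depends only on $E_\pm$.
\end{corollary}

\begin{proof}
Write $h=\theta+h_1(\xi)/z+\cdots$. By Theorem \ref{exist}, $h_1$ is continuous. By Theorem \ref{finite}, $h_1'=p_1$ off $\Xi_0$.

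Let $\xi\notin\Xi$. Identity \eqref{ray} shows that $zs(z)$ has a limit along the ray, and this limit does not depend on $t$. Its $(1,1)$ entry then gives $(m_1)_{11}=-ith_1+O(1)$. By \eqref{rec}, this proves the claim when $\xi_1,\xi_2\notin\Xi$. The general case follows from the positivity of $|q|^2$ and the continuity of $h_1$. The continuity of $p_1$ is Lemma \ref{pcont}.
\end{proof}

\begin{remark}
We do not know whether $\Ps$ can be nonempty, or whether $k>2$ can occur throughout a sector. Theorem \ref{main} covers both possibilities. For the pure step $L=0$, put $z_\pm=z-B_\pm$ and $\delta=\delta_+-\delta_-$. A branch of $\omega$ vanishes only where the two constant Lax matrices have a common eigenvector, that is, where
\[
A_+^2z_-^2+A_-^2z_+^2-2A_+A_-z_+z_-\cos\delta+A_+^2A_-^2\sin^2\delta=0.
\]
For given $E_\pm$ it follows that $b\equiv0$ for all but finitely many $\delta$ modulo $2\pi$. This always includes $\delta=0$ and $\delta=\pi$, since the equation then has no nonreal roots.
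\end{remark}

\end{document}
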